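\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\En}{\mathbf E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cB}{\mathcal B}

\title[Gas dynamics with large data]{Global entropy solutions of one-dimensional gas dynamics for large periodic data with a shock}
\author{Claude}
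\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct global entropy solutions of the full one-dimensional Euler system for a polytropic gas with $1<\gamma<3$. The data are periodic, of arbitrary amplitude and arbitrary finite total variation. They must emit at least one shock, and every jump that emits none must be weak, or locally a Riemann datum without cavitation. We deduce global existence for all piecewise constant data that do not cavitate, and for a set of smooth data that is dense in the uniform norm. On bounded time intervals the solutions are bounded and stay away from vacuum. The proof uses a convex relaxation similar to the one behind Vorotnikov's form of Dafermos' principle. We show that a solution with a shock, unlike a strong solution, can be undercut by a subsolution, and that the energy so saved pays for a global continuation. An exact computation of the rank-one hull then leads back to genuine solutions.
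\end{abstract}
\maketitle

Keywords: Euler equations, large data, entropy solution, subsolution, Dafermos' principle, convex integration

\textbf{MSC [2020] 35L65, 35Q31, 35D30, 76N10}

\section{Introduction}

Smooth flows of an inviscid gas usually develop shocks, so a global theory has to deal with weak solutions. In the mass coordinate $x$, the equations of a polytropic gas read
\begin{equation}\label{euler}
v_t-u_x=0,\qquad u_t+p_x=0,\qquad \Big(\frac{u^2}2+W\Big)_t+(up)_x=0,\qquad \kappa_t\ge0 .
\end{equation}
Here $v$ is the specific volume, $u$ is the velocity, $\log\kappa$ is the specific entropy, and
$$p=p(v,\kappa)=\kappa v^{-\gamma},\qquad W=W(v,\kappa)=\frac{\kappa v^{1-\gamma}}{\gamma-1}.$$
It is a long-standing question whether \eqref{euler} has global solutions for large data, see \cite{Br24,Daf}.

Glimm \cite{Gl} treated data of small total variation on the line. Liu \cite{Liu} and Temple \cite{Te} allowed larger variation when $\gamma$ is correspondingly close to $1$. For general large $BV$ data there are local results \cite{Sch}. Compensated compactness settles the isentropic system \cite{DP83,LPS}, but it relies on a supply of entropies that \eqref{euler} lacks. In the periodic case even small data are an obstacle, because sound waves resonate with entropy waves \cite{MR}. The best general result known to us is the life span of order $\epsilon^{-2}$ for data of size $\epsilon$, due to Qu and Xin \cite{QX}. Special time-periodic solutions were found by Temple and Young \cite{TY}.

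In several space dimensions, convex integration \cite{MS,DS} turns subsolutions into solutions. This gives global solutions obeying the integrated energy inequality for dense sets of data \cite{SW,CVY21}, and recently for all $L^2$ data in the incompressible case \cite{Inc}. These constructions use transversal oscillations, which do not exist in one dimension. The rank-one geometry of one-dimensional systems with an entropy was brought up by Kirchheim, M\"uller and \v Sver\'ak \cite{KMS}. For convex pressure laws the usual $T_4$ and $T_5$ configurations are absent \cite{LP,JT,KS}. One-dimensional convex integration has been carried out for certain $2\times2$ systems in \cite{CVY24}, and, with a convex entropy and a specially designed pressure law, by Krupa \cite{Kr}.

A relaxation similar to ours appears in Vorotnikov's work \cite{V25,V26} on Brenier's variational scheme \cite{Bre}. There the flux is made convex by adding a multiple of the conserved ``entropy'', which for us is the energy. It is then replaced by an unknown that dominates it, and the total entropy of the resulting subsolution is read off from the trace of that unknown. Dafermos' principle, in the form proved in \cite{V25}, says that no subsolution undercuts a strong solution.

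In this paper we use a similar comparison as a tool for existence. The pressure is relaxed to an unknown $P\ge p$, and the excess is charged at half its trace, which gives the total energy
\begin{equation}\label{Kt}
\tilde K(t)=\int\Big(\frac{u^2}2+W+\frac{(P-p)v}2\Big)dx .
\end{equation}
Strong solutions cannot be undercut in this sense. We prove three further facts.
\begin{enumerate}
\item A single shock can be undercut, and the saved energy can be spread over the whole gas at finite speed.
\item Any positive saving allows one to continue the relaxed motion for all time, however large it is.
\item The price in \eqref{Kt} is the true one. Bounded oscillations at fixed entropy can produce the excess pressure at any slightly higher cost, together with an arbitrary energy flux.
\end{enumerate}
Together they give global entropy solutions for large periodic $BV$ data that emit a shock (Theorem \ref{t:main}). No a priori $L^\infty$ or $BV$ estimate in the large is needed. We do not reach all data; Remark \ref{r:scope} lists what is left out.

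The paper is organized as follows. Section \ref{s:local} recalls the local theory and states the results. Section \ref{s:relax} introduces the relaxation. Sections \ref{s:hull} and \ref{s:ci} prove (3), Section \ref{s:shock} proves (1), and Section \ref{s:global} proves (2) and the main theorem. Appendix \ref{app} contains a computation for small oscillations.

\section{Entropy solutions}\label{s:local}

Throughout, $1<\gamma<3$, $\T=\R/\mathbb Z$ and $U=(v,u,\kappa)$.

\begin{definition}[Entropy solutions]
A function $U$ on $[0,\infty)\times\T$ is a \emph{global entropy solution} with datum $U_0$ if
\begin{itemize}
\item $v,1/v,u,\kappa,1/\kappa$ are bounded on bounded time intervals, and $v,\kappa>0$;
\item the three conservation laws in \eqref{euler} hold in the sense of distributions, with datum $U_0$;
\item for a.e. $x$, the function $\kappa(\cdot,x)$ is nondecreasing and not smaller than $\kappa_0(x)$.
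\end{itemize}
\end{definition}

By Wagner's theorem \cite{Wa}, such a function corresponds to a weak solution of the Eulerian equations. That solution satisfies the entropy inequality for every nondecreasing function of the specific entropy.

We write $f\in\cB$ if $f(t,x)$ is continuous at almost every point and, on compact time intervals,
$$\|f(t)\|_\infty+\operatorname{TV}f(t)\le C,\qquad \|f(t)-f(s)\|_{L^1}\le C|t-s|.$$
This class is stable under composition with smooth maps.

\begin{proposition}[Small data, {\cite{Gl}, \cite[Chapters 7--10]{Br}}]\label{p:glimm}
For each compact $\mathcal C\subset\{v,\kappa>0\}$ there are $\delta_0,L_0,C_0>0$ with the following property. To every $U_0:\R\to\mathcal C$ with $\operatorname{TV}U_0<\delta_0$ one can assign a global entropy solution $U\in\cB$ on the line whose oscillation is at most $C_0\operatorname{TV}U_0$. Its restriction to a triangle $\{|x-x_0|<\ell-L_0t\}$ depends only on the datum on the base.
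\end{proposition}

We also use the classical solution of the Riemann problem \cite{Daf,Sm}. It consists of a backward wave, a contact discontinuity at $x=0$ and a forward wave. Vacuum can appear only between two rarefactions. The velocity increases with $x$ across a rarefaction and is continuous across the contact, so a downward jump of $u$ always emits a shock. A shock has nonzero speed and strictly increases $\kappa$ on the particles that cross it.

\begin{assumption}[Data]\label{a:data}
The datum $U_0\in BV(\T)$ takes values in a compact set $\mathcal C\subset\{v,\kappa>0\}$. Each of its jumps has at least one of the following properties:
\begin{enumerate}
\item[(a)] its Riemann solution contains a shock;
\item[(b)] its size is less than $\delta_0(\mathcal C)$;
\item[(c)] near the jump $U_0$ is constant on each side, and the Riemann solution has no vacuum.
\end{enumerate}
At least one jump, which may be arbitrarily weak, has property \emph{(a)}.
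\end{assumption}

\begin{theorem}[Global existence]\label{t:main}
Under Assumption \ref{a:data}, system \eqref{euler} has a global entropy solution, and in fact infinitely many.
\end{theorem}

\begin{corollary}\label{c:main}
Global entropy solutions exist
\begin{enumerate}
\item[(i)] for every piecewise constant datum on $\T$ whose Riemann problems have no vacuum;
\item[(ii)] for every datum that has an entropy solution $U\in C([0,t_*];L^1)$ with $U(t_*)$ satisfying Assumption \ref{a:data};
\item[(iii)] for a set of $C^\infty$ data that is uniformly dense among the continuous data with $v_0,\kappa_0>0$.
\end{enumerate}
\end{corollary}

\section{The relaxed setting}\label{s:relax}

A \emph{state} is a vector $z=(v,u,P,E,Q,\kappa)\in\R^6$ with $v,\kappa>0$. We consider the linear system
\begin{equation}\label{lin}
v_t-u_x=0,\qquad u_t+P_x=0,\qquad E_t+Q_x=0 .
\end{equation}
The internal energy $\ep$ and the three \emph{defects} $r,e,j$ of a state are
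$$\ep=E-\frac{u^2}2,\qquad r=P-p(v,\kappa),\qquad e=\ep-W(v,\kappa),\qquad j=Q-uP .$$
The conservation laws in \eqref{euler} amount to \eqref{lin} together with $z\in\cK:=\{r=e=j=0\}$. We identify $U$ with the corresponding point of $\cK$.

For $P>0$ let $W^*(P,\kappa)=\kappa^{1/\gamma}P^{1-1/\gamma}/(\gamma-1)$, which is the value of $W$ at pressure $P$. Put
\begin{equation}\label{En}
\En_\lambda(v,u,P,\kappa)=\frac{u^2+Pv}2+\frac{3-\gamma}2\big[(1-\lambda)W(v,\kappa)+\lambda W^*(P,\kappa)\big].
\end{equation}
For $\lambda\in[0,1]$ this is strictly increasing in $P$ and in $\kappa$. It is strictly increasing in $\lambda$ when $r>0$, and it equals $u^2/2+W$ when $r=0$. Moreover,
$$\En_0=\frac{u^2}2+W+\frac{rv}2$$
is the integrand of \eqref{Kt}. The open set of \emph{strict states} is
$$\cS=\{z:\ r>0,\ \En_0<E<\En_1\}.$$
It imposes no restriction on $Q$.

\begin{definition}[Subsolutions]\label{d:sub}
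A \emph{subsolution} is a solution $z$ of \eqref{lin} with datum $U_0$, together with an open set $O\subset\{t>0\}$, such that
\begin{itemize}
\item $v,u,P,E,\kappa\in\cB$, the function $\kappa$ is nondecreasing in $t$, and $\kappa\ge\kappa_0$;
\item on each bounded time interval, $z$ lies in a compact subset of $\cS$ a.e. in $O$, and in a compact subset of $\cK$ a.e. outside $O$.
\end{itemize}
\end{definition}

Where $Q$ is free, only the total energy matters. Set $K_0=\int_\T\big(u_0^2/2+W(v_0,\kappa_0)\big)dx$.

\begin{definition}[Relaxed motions]
A \emph{relaxed motion} is a quadruple $(v,u,P,\kappa)\in\cB$ that solves the first two equations of \eqref{lin}, has $r\ge0$ and $\kappa$ nondecreasing in $t$, and has $v,\kappa$ locally bounded away from zero. It is \emph{strict} if $\inf r>0$ and $\sup\tilde K<K_0$ on compact time intervals.
\end{definition}

The next statement adapts the time-weighted argument of \cite[Section 4]{V25}. It is not used later, but it explains why our construction has to start at a shock.

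\begin{proposition}[Dafermos' principle]\label{p:daf}
Let $(\bar v,\bar u,\kappa_0)$ be a Lipschitz solution of \eqref{euler} on $[0,T]$. For every relaxed motion with the same datum, and all large $\Lambda$,
$$\int_0^Te^{-\Lambda t}\big(\tilde K(t)-K_0\big)dt\ge0 .$$
\end{proposition}

\begin{proof}
Write $\tilde K-K_0=R+I$, where $I=\int\big[\bar u(u-\bar u)-\bar p(v-\bar v)\big]dx$. Since $W$ is convex in $v$ and $\En_0$ increases with $\kappa$, the remainder $R$ controls $\int\big[|v-\bar v|^2+|P-p(v,\kappa_0)|\big]dx$. The equations give $I(0)=0$ and
$$I'=\int\bar u_x\big[P-\bar p-p_v(\bar v,\kappa_0)(v-\bar v)\big]dx\ge-CR .$$
Let $\mathfrak h=e^{-\Lambda t}$ and $\mathfrak H(t)=\int_t^T\mathfrak h\le\mathfrak h/\Lambda$. Then $\int_0^T\mathfrak h(R+I)=\int_0^T(\mathfrak hR+\mathfrak HI')\ge0$ for $\Lambda\ge C$.
\end{proof}

\section{The hull of the constitutive set}\label{s:hull}

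Plane waves of \eqref{lin} at fixed entropy oscillate in the directions
\begin{equation}\label{cone}
(s,-\sigma s,-\sigma^2s,k,\sigma k,0)\quad\text{and}\quad(0,0,0,0,k,0),\qquad s,k,\sigma\in\R .
\end{equation}
A segment parallel to such a vector is a \emph{wave segment}. Let $A^{lc}$ be the set obtained from $A$ by adding, any finite number of times, the wave segments that join points already present. It lies in the convex hull of $A$, and it is open if $A$ is open.

Given a state $z$ and $\sigma,\beta\in\R$, take $k=(\beta-\sigma u)s$ in \eqref{cone}. Along the resulting line $z(s)$ through $z$ we have
\begin{equation}\label{line}
\begin{gathered}
v(s)=v+s,\qquad u(s)=u-\sigma s,\qquad P(s)=P-\sigma^2s,\\
\ep(s)=\ep+\beta s-\tfrac12\sigma^2s^2,\qquad j(s)=j+\sigma(\beta+P)s-\sigma^3s^2 .
\end{gathered}
\end{equation}
In particular,
\begin{equation}\label{hug}
j(s)-j=\sigma\Big[\ep(s)-\ep+\tfrac12\big(P+P(s)\big)s\Big].
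\end{equation}
It also follows that
$$w:=\frac{2\ep-Pv}{3-\gamma}$$
is affine along wave segments. This is an instance of the div-curl identity. We have $w=W=W^*=\ep$ on $\cK$, and $\cS=\{P>0,\ W<w<W^*\}$.

\begin{definition}[Reducible sets]
An open set $\cV\Subset\{v,\kappa>0\}$ of states is \emph{reducible} if, for every $\eta>0$,
$$\cV\subset\big(\cV\cap\{|r|+|e|+|j|<\eta\}\big)^{lc}.$$
We denote by $\cU$ the union of all reducible sets.
\end{definition}

This is a variant of the in-approximations of \cite{MS}. Finite unions of reducible sets are reducible, and $\cV^{lc}$ is reducible together with $\cV$. Hence $\cU=\cU^{lc}$, and each compact subset of $\cU$ lies in a reducible set $\cV=\cV^{lc}$. The definition also gives a minimum principle:
\begin{equation}\label{minp}
\parbox{0.8\textwidth}{a continuous function that is concave along the wave segments in $\cV^{lc}$ and nonnegative on $\cK$ is nonnegative on $\cV$.}
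\end{equation}

\begin{lemma}[Small defects]\label{l:small}
Every neighbourhood of a point $z_0\in\cK$ contains a point of $\cU$ with $j=0$, $e>0$ and the same $\kappa$ as $z_0$.
\end{lemma}

The proof is given in Appendix \ref{app}. We now pass from small defects to arbitrary ones.

\begin{theorem}[The hull]\label{t:hull}
$\cU=\cS$.
\end{theorem}

\begin{proof}
The function $P$ is linear and positive near $\cK$, so $P>0$ on $\cU$. Apply \eqref{minp} to $w-W$, $W^*-w$ and $\ep-w$. Since $\cU$ is open, we get $\cU\subset\cS$. We also get $0<w\le\ep$, that is,
\begin{equation}\label{ratio}
0<(\gamma-1)\ep\le Pv<2\ep\quad\text{on }\cU .
\end{equation}

For the converse, note that the Galilean maps $(u,E,Q)\mapsto(u+a,E+au+a^2/2,Q+aP)$ and the scalings
$$(v,u,P,E,Q)\mapsto\big(\lambda v,\ \lambda^{\frac{1-\gamma}2}u,\ \lambda^{-\gamma}P,\ \lambda^{1-\gamma}E,\ \lambda^{\frac{1-3\gamma}2}Q\big)$$
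are affine and preserve $\cK$ and the directions \eqref{cone}. They therefore preserve $\cU$. Fix $\kappa$. By Galilean invariance, membership in $\cU$ depends only on $(v,P,\ep,j)$. Let $H$ be the set of triples $(v,P,\ep)$ that belong to $\cU$ with $j=0$. It is open and invariant under scaling.

\emph{Step 1: mixing.} Let $A,B\in H$ satisfy
\begin{equation}\label{AB}
\ell:=v_A-v_B>0,\qquad P_B>P_A,\qquad \ep_B-\ep_A=\tfrac12(P_A+P_B)\ell .
\end{equation}
Take the line \eqref{line} from $B$ with $j(0)=0$, $\sigma^2=(P_B-P_A)/\ell$ and $\beta=-P_A$. It reaches $A$ at $s=\ell$, and $j(s)=\sigma^3s(\ell-s)$. Use both signs of $\sigma$, and then the second direction in \eqref{cone}. We find that, for $0\le s\le\ell$,
\begin{equation}\label{mix}
\big(v_B+s,\ P_B-\sigma^2s,\ \ep_B-P_As-\tfrac12\sigma^2s^2,\ j\big)\in\cU\quad\text{if }|j|\le|\sigma|^3s(\ell-s).
\end{equation}

\emph{Step 2: the scale-invariant quantity $\zeta=\ep v^{\gamma-1}$ is unbounded on $H$.} On $\cK$ we have $\zeta=\kappa/(\gamma-1)$ and $Pv^\gamma=\kappa$. By Lemma \ref{l:small}, $\zeta$ takes some value $\zeta_0>\kappa/(\gamma-1)$ on $H$. By the same lemma there are $\eta\in(0,1)$ and $A_0\in H$ such that, at $A_0$,
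$$\zeta\le(1-\eta)\zeta_0,\qquad Pv^\gamma\le(1-\eta)(\gamma-1)\zeta_0 .$$
Let $B\in H$ have $\zeta(B)\ge\zeta_0$, and rescale it so that $v_B=1$. Let $A$ be the rescaling of $A_0$ with $v_A=1+\ell$. For every $\ell\ge0$, \eqref{ratio} gives
$$\ep_A\le(1-\eta)\ep_B,\qquad P_A\le(1-\eta)(\gamma-1)\ep_B<P_B<2\ep_B .$$
The function $\ep_B-\ep_A-\frac12(P_A+P_B)\ell$ is positive at $\ell=0$ and tends to $-\infty$. So \eqref{AB} holds for some $\ell$. For this $\ell$ we have $\ell\ge\eta/2$, and hence $\sigma^2\le4\ep_B/\eta$. By \eqref{mix}, for each $s\in[0,\eta/2]$ the set $H$ contains a point with
$$\zeta\ge\zeta(B)\,\big(1-(1-\eta)(\gamma-1)s-2s^2/\eta\big)(1+s)^{\gamma-1}.$$
For a small fixed $s>0$, the factor after $\zeta(B)$ exceeds $1$ and does not depend on $B$. The claim follows by iteration.

\emph{Step 3: every point of $H$ belongs to $\cU$ with any value of $j$.} Fix $Z=(v,P,\ep)\in H$ and $J>0$. Choose $B_n\in H$ with $\zeta(B_n)\to\infty$. Let $B$ be the rescaling of $B_n$ with
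$$v_B=v-\ell,\qquad \frac v3\le\ell\le\frac{4v}{\gamma+3}.$$
As $n\to\infty$, the quantities $\ep_B$, $P_B$ and $\sigma:=\sqrt{(P_B-P)/\ell}$ tend to infinity uniformly in $\ell$. Take the line \eqref{line} from $B$ with $j(0)=0$, and choose $\beta$ so that it passes through $Z$ at $s=\ell$. By \eqref{hug},
$$j(\ell)=\sigma\Big[\ep_B\Big(\frac{P_Bv_B}{\ep_B}\cdot\frac{\ell}{2(v-\ell)}-1\Big)+\ep+\frac{P\ell}2\Big].$$
By \eqref{ratio}, the inner parenthesis is at most $-1/2$ at the left end of the range of $\ell$, and at least $1$ at the right end. For large $n$ we can therefore choose $\ell$ with $j(\ell)=J$.

Then $j(s)=\sigma^3s(\ell'-s)$, where $\ell'-\ell=J/(\sigma^3\ell)>0$. Let $A$ be the point of the line at $s=\ell'$. We have $v_A\to v$ and $P_A-P=-J/(\sigma\ell)\to0$. Formula \eqref{hug}, applied between $Z$ and $A$, gives $\ep_A\to\ep$. As $H$ is open, $A\in H$ for large $n$. Since $j$ vanishes at $A$ and at $B$, these points satisfy \eqref{AB}. Now \eqref{mix} shows that $(Z,j)\in\cU$ for all $|j|\le J$.

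\emph{Step 4: chords.} Use $(v,P,w)$ as coordinates on $H$. Two points $A,B\in H$ with $(v_A-v_B)(P_A-P_B)<0$ lie on a line \eqref{line}, and this line is straight in the new coordinates. By Step 3 both endpoints remain in $\cU$ when a constant is added to $j$. Hence the segment $[A,B]$ lies in $H$.

Let $\Gamma=\{(v,p(v,\kappa),W(v,\kappa)):v>0\}$. By Lemma \ref{l:small} and scaling, $H$ contains the curves $\operatorname{diag}(1,a,b)\Gamma$ for a sequence $(a,b)\to(1,1)$. So it contains all their chords. The set $\Omega=\{P>0,\ W<w<W^*\}$ is open. It therefore suffices to show that $\Omega$ is covered by the chords of $\Gamma$.

Let $P>p(v,\kappa)$. The line of slope $-\sigma^2$ through $(v,P)$ meets the graph of $p$ over two points $v_1<v<v_2$. Write $v=\theta v_1+(1-\theta)v_2$. Over $(v,P)$ the corresponding chord has the height
$$w(\sigma)=\theta W(v_1,\kappa)+(1-\theta)W(v_2,\kappa),$$
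which is continuous in $\sigma>0$. As $\sigma\to\infty$ we have $v_1\to0$, $v_2\to v$ and $\theta\to0$. Also $\theta W(v_1,\kappa)\le Pv_1/(\gamma-1)$, so $w(\sigma)\to W(v,\kappa)$. As $\sigma\to0$ we have $p(v_1,\kappa)\to P$, $v_2\to\infty$ and $\theta\to1$, so $w(\sigma)\to W^*(P,\kappa)$. Thus $\Omega\subset H$, and Step 3 gives $\cS\subset\cU$.
\end{proof}

\section{From subsolutions to solutions}\label{s:ci}

We follow the Baire category method of \cite{Ki,DS}. The fluxes are controlled by the device of \cite{V25}: they become convex once a multiple of the energy is added.

\begin{theorem}[Convex integration]\label{t:ci}
If there is a subsolution $\bar z$ on $[0,\infty)$ with $O\ne\emptyset$, then there are infinitely many global entropy solutions with the same datum and the same $\kappa$.
\end{theorem}

\begin{proof}
We modify $\bar z$ separately in each set $O\cap\{n<t<n+1\}$. So we may assume that $O$ is bounded and that $\bar z$ maps it into a compact subset of $\cS$. By a \emph{perturbation} we mean a smooth compactly supported solution of \eqref{lin} with zero $\kappa$-component. Perturbations have zero mean.

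\emph{Step 1: we may assume that $Q$ too is continuous a.e.} By Vitali's theorem, almost all of $O$ is covered by disjoint open squares on which the other five components oscillate by less than $\eta$. On each square, $(E,Q)=(\psi_x,-\psi_t)$ with $\psi$ Lipschitz. Replace $\psi$ by $\sum_i\varphi_i\psi_i$, where $(\varphi_i)$ is a locally finite partition of unity in the square and the $\psi_i$ are sufficiently fine mollifications of $\psi$. The new function is smooth and has the same boundary values. Its gradient lies within $\eta$ of the convex hull of the range of $\nabla\psi$. For small $\eta$, the new $\bar z$ solves \eqref{lin} and still lies in a compact subset of $\cS$. By Theorem \ref{t:hull}, it takes values in a reducible set $\cV=\cV^{lc}$.

\emph{Step 2: the energy defect controls the other defects.} Take a compact box in the variables $(v,u,\kappa)$, with $v,\kappa>0$, that contains the projection of $\cV$. For large $C$, the functions $C(u^2/2+W)\pm p$ and $C(u^2/2+W)\pm up$ are convex in $(v,u)$ on this box. Thus $Ce\pm(P-p)$ and $Ce\pm(Q-up)$ are concave at fixed $\kappa$. By \eqref{minp},
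\begin{equation}\label{control}
|P-p|\le Ce,\qquad |Q-up|\le Ce\qquad\text{on }\cV .
\end{equation}
By concavity, these inequalities pass to weak-$*$ limits of $\cV$-valued maps with a common $\kappa$.

\emph{Step 3: the cell problem.} For $z\in\cV$, let $f(z)\ge0$ be the infimum of $\int_{(0,1)^2}e(z+y)$ over the perturbations $y$ in $(0,1)^2$ for which $z+y$ takes values in $\cV$. We claim that $f=0$. Since $f\le e$ and $\cV$ is reducible, it suffices to prove that $f(z)\le\max f(z_\pm)$ whenever $z=\theta z_++(1-\theta)z_-$ lies inside a wave segment in $\cV$.

Let $h$ be a smooth $1$-periodic function with zero mean and values in $[-\theta,1-\theta]$, which takes the two extreme values on intervals of total length greater than $1-\eta$. Let $h_1,h_2$ be periodic with $h_2'=h_1$ and $h_1'=h$. Let $0\le\varphi\le1$ be a cutoff function in $(0,1)^2$ that equals $1$ on a square of area $1-\eta$. Put
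$$y=(\phi_{xx},\phi_{xt},-\phi_{tt},\psi_x,-\psi_t,0).$$
If $z_+-z_-$ is the first vector in \eqref{cone}, we take
$$\phi=sn^{-2}\varphi\,h_2(n(x-\sigma t)),\qquad\psi=kn^{-1}\varphi\,h_1(n(x-\sigma t)).$$
If it is the second one, we take $\phi=0$ and $\psi=-kn^{-1}\varphi\,h_1(nt)$. Then $z+y$ lies within $O(1/n)$ of the segment, hence in $\cV$ for large $n$. It equals $z_\pm$ on open sets of total area at least $1-3\eta$. We fill most of these sets with finitely many disjoint squares and insert rescaled, almost optimal perturbations of $z_\pm$. This gives $f(z)\le\max f(z_\pm)+C\eta$, and the claim follows.

\emph{Step 4: category.} Let $X_0$ consist of the maps $\bar z+y$ that lie in $\cV$ a.e., where $y$ is a perturbation in $O$. Its weak-$*$ closure $X$ is compact and metrizable. The functional $I(z)=\int_Oe(z)$ is concave, hence upper semicontinuous on $X$. So the sets $\{I<1/n\}$ are open.

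They are also dense. Let $z\in X_0$. At almost every point $z$ is continuous and its value lies in $\cV$. For this value, Step 3 gives a perturbation with mean defect less than $\eta$. Rescale it to a square centred at the point and add it to $z$. On every sufficiently small square, the sum lies in $\cV$ and the mean of $e$ is less than $2\eta$. Finitely many disjoint squares of this kind, with sides less than $\eta$, cover $O$ up to measure $\eta$. We obtain $z_\eta\in X_0$ with $I(z_\eta)\le C\eta$. The difference $z_\eta-z$ is uniformly bounded and has zero mean on each square, so it tends to zero weakly-$*$.

By Baire's theorem, $\{I=0\}$ is dense in $X$. It does not contain $\bar z$, so it is infinite. By \eqref{control}, its elements lie a.e. in a compact subset of $\cK$. For each of them $z-\bar z$, extended by zero, solves \eqref{lin} on $\R\times\T$. Hence the equations and the datum are preserved.
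\end{proof}

\section{Undercutting a shock}\label{s:shock}

For $L>0$ let $\chi(t,x)=t^2(1-y^2)_+^2$ for $t>0$, where $y=x/(Lt)$, and let $\chi=0$ for $t\le0$. This function is of class $C^{1,1}$. Therefore
$$Y_L:=(-\chi_{xx},-\chi_{xt},\chi_{tt})=\Big(\frac{4-12y^2}{L^2},\ \frac{8y^3}L,\ 2+6y^4\Big)\mathbf 1_{\{|x|<Lt\}},$$
regarded as a triple $(v,u,P)$, solves the first two equations of \eqref{lin} with zero datum. Let $(v,\kappa)$ range over a compact set. If $L$ is large and $\delta>0$ is small, then
\begin{equation}\label{raise}
\text{adding $\delta Y_L$ increases $r$ by at least $\delta$ in $\{|x|<Lt\}$.}
\end{equation}

\begin{lemma}[A strict fan]\label{l:fan}
Suppose that the Riemann solution $z^R(x/t)$ with states $z_\pm\in\cK$ contains a shock. For every large $L$ there is a self-similar subsolution $z^F$ on the line with the same datum and with $O=\{|x|<Lt\}$, which equals $z_\pm$ for $\pm x>Lt$.
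\end{lemma}

\begin{proof}
Let $\xi=x/t$, and let $I$ be the interval between $0$ and the speed of the shock. On $I$, the function $\kappa^R$ exceeds its initial value by some $\eta_0>0$. Take $L$ larger than all the wave speeds. For $\delta\ge0$ and $0\le\eta\le\eta_0$ put
$$(v,u,P)=(v^R,u^R,P^R)+\delta Y_L,\qquad\kappa=\kappa^R-\eta\mathbf 1_I,\qquad E=\En_{1/2}(v,u,P,\kappa).$$
Then $\kappa$ is nondecreasing in time and not smaller than its initial value. By \eqref{raise}, $r\ge\delta$ for $|\xi|<L$. Let $D=E-E^R$ and $F(\delta,\eta)=\int_{-L}^LD\,d\xi$.

We have $F(0,\eta_0)<0$, because $\En_{1/2}$ increases with $\kappa$. If $\eta=0$, then $\En_{1/2}\ge u^2/2+W+rv/2$ gives
$$D\ge\delta/C-C\delta/L\qquad\text{for }|\xi|<L,$$
with $C$ independent of $L$. For large $L$ and small $\delta>0$ we thus have $F(\delta,0)>0>F(\delta,\eta_0)$. Choose $\eta$ with $F(\delta,\eta)=0$, and set
$$Q=Q^R+\xi D(\xi)-\int_{-\infty}^\xi D .$$
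The third equation of \eqref{lin} holds, and $Q=Q^R$ for $|\xi|>L$.
\end{proof}

\begin{proposition}[Spreading the gap]\label{p:spread}
Under Assumption \ref{a:data} there are $0<t_1<\tau$ and a subsolution on $[0,\tau]$ that takes values in a compact subset of $\cS$ on $[t_1,\tau]\times\T$.
\end{proposition}

\begin{proof}
\emph{Step 1: a local subsolution.} Mark one jump of type (a), and also all jumps of type (a) and size at least $\delta_0$. There are finitely many marked points. Near any other point the problem has a local entropy solution, given by Proposition \ref{p:glimm} or by the Riemann solution.

Consider a marked point, say $x=0$, with one-sided limits $z_\pm$. Let $z^-$ be the solution from Proposition \ref{p:glimm} whose datum equals $U_0$ on a short interval $(-\ell,0)$ and is continued by its endpoint limits. Define $z^+$ in the same way from $(0,\ell)$. Take $z^F$ from Lemma \ref{l:fan} with $L>L_0$, and put
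$$z=z^F+(z^--z_-)+(z^+-z_+).$$
This solves \eqref{lin}, has the datum $U_0$ near $0$, and its $\kappa$ is nondecreasing. For $\pm x>Lt$ it coincides with the exact solution $z^\pm$. The variation of the data of $z^\pm$ on $|x|<(L+L_0)t$ tends to zero with $t$. By Proposition \ref{p:glimm}, $z-z^F\to0$ uniformly on $|x|<Lt$. For a short time, then, $z$ lies in a compact subset of $\cS$ in this cone.

For a short time the local pieces agree on their overlaps, by the last statement of Proposition \ref{p:glimm}. They form a subsolution on some interval $[0,\tau]$, and $O$ is a nonempty union of cones.

\emph{Step 2: a faster and weaker cone.} We may assume that $(\tau/2,\tau)\times I\subset O$, where $I$ is a short interval centred at $0$. Fix a large $L>4/\tau$. Add to $(v,u,P)$ the locally finite sum
$$\delta\sum_{n\in\mathbb Z}Y_L(t-\tau/2,x-n).$$
Let $O'$ be the union of the new cones. For small $\delta$, \eqref{raise} gives $r\ge\delta$ in $O'$. Let $D_0$ be the resulting change of $\En_{1/2}(v,u,P,\kappa)$. Choose $\varphi\in C_c^\infty(I)$ with integral $1$. We add to $E$ and to $Q$, respectively,
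$$D=D_0-\varphi(x)\int_\T D_0\,dx\qquad\text{and}\qquad-\p_t\int_{-1/2}^xD .$$
Since $D\in\cB$ has zero spatial mean, its primitive is periodic and Lipschitz. So the new $Q$ is bounded and \eqref{lin} holds. At each time $D$ is supported in the union of $I$ and the section of $O'$, and this union is an interval centred at $0$. Hence nothing changes outside $O\cup O'$.

In $O$, all components except $Q$ change by $O(\delta)$. In $O'\setminus O$ we have $E=\En_{1/2}$ and $r\ge\delta$. For small $\delta$ we obtain a subsolution with the open set $O\cup O'$. At time $t_1=3\tau/4$ the set $O'$ already covers $\T$.
\end{proof}

On $[t_1,\tau]$ the difference $E-\En_0$ is bounded below by a positive constant, while $\int E\,dx=K_0$. So $(v,u,P,\kappa)$ is a strict relaxed motion there, in contrast with Proposition \ref{p:daf}.

\section{Global continuation}\label{s:global}

We first make the motion smooth, and then continue it by averaging a finite chain of particles. A subscript $h$ denotes spatial convolution with a smooth probability density of width $h$.

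\begin{lemma}[Smoothing]\label{l:smooth}
A strict relaxed motion on $[t_1,\tau]$ can be replaced by another one that has the same value at $t_1$ and whose value at $\tau$ is smooth in $x$.
\end{lemma}

\begin{proof}
First replace $\kappa$ by $\kappa_1=\kappa(t_1,\cdot)$. This does not decrease $r$ or increase $\tilde K$. Let $r\ge3\delta$ and $\tilde K\le K_0-3\delta$. Fix $M$ with $p(M,1+\sup\kappa_1)\le\delta$.

Let $\eta\in(0,1)$. Since $\kappa_1\in BV$, there are a finite union $N$ of intervals of total length less than $\eta$ and a smooth function $\kappa_2$ such that
$$\kappa_1\le\kappa_2\le1+\sup\kappa_1,\qquad\kappa_2\le\kappa_1+\eta\ \text{ outside }N .$$
Take a smooth $b$ with $0\le b\le M$, $b=M$ on $N$ and $\int b\le2M\eta$. Let $f$ be periodic with zero mean and $f''=b-\int b$. Then $f$ and $f'$ are $O(\eta)$ uniformly.

Divide $[t_1,\tau]$ into three equal parts. Let $a(t)$ rise smoothly from $0$ to $1$ inside the first part, and add $(af'',a'f',-a''f)$ to $(v,u,P)$. In the second part, raise $\kappa$ linearly from $\kappa_1$ to $\kappa_2$. These operations change $P$ by $O(\eta)$. They increase $p(v,\kappa)$ by at most $O(\eta)$, except on $N$ after the first part, where $p\le\delta$. The variables stay in a fixed compact set and change by $O(\eta)$ in $L^1$. Hence
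$$r\ge2\delta-O(\eta),\qquad\tilde K\le K_0-3\delta+O(\eta).$$
We fix a small $\eta$.

Now let $a(t)$ rise from $0$ to $1$ inside the third part. Let $\phi$ have zero spatial mean and satisfy $\phi_{xx}=v_h-v$. Then $\phi_{xt}=u_h-u$ and $-\phi_{tt}=P_h-P$. By the $BV$ bounds, $\phi,\phi_x,\phi_t$ are $O(h)$ uniformly. Adding $\big((a\phi)_{xx},(a\phi)_{xt},-(a\phi)_{tt}\big)$ turns $(v,u,P)$ into
$$(1-a)(v,u,P)+a(v_h,u_h,P_h)+O(h).$$
Since $p$ is convex in $v$ and $\kappa_2$ is smooth, Jensen's inequality shows that the lower bound for $r$ drops by at most $O(h)$. The change of $\tilde K$ is $O(h)$ as well. For small $h$ the motion remains strict, and at time $\tau$ it equals $(v_h,u_h,P_h,\kappa_2)$.
\end{proof}

\begin{proposition}[Continuation]\label{p:chain}
Let $(v_*,u_*,P_*,\kappa)$ be smooth functions on $\T$ with $v_*,\kappa>0$, $r>0$ and $\int\En_0\,dx<K_0$. They are the initial value of a smooth strict relaxed motion on $[0,\infty)$ in which $\kappa$ does not depend on time.
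\end{proposition}

\begin{proof}
Subtracting the mean velocity changes $\tilde K$ and $K_0$ by the same constant, so we assume $\int u_*=0$.

\emph{Step 1: Eulerian variables.} Put $X_*(x)=\int_0^xv_*$ and $V=X_*(1)$. Define $V$-periodic functions by $\rho_*\circ X_*=1/v_*$ and $m_*\circ X_*=u_*/v_*$. Suppose that $(\rho,m,\Pi)$ is a smooth $V$-periodic solution of
\begin{equation}\label{eul}
\rho_t+m_X=0,\qquad m_t+\Pi_X=0
\end{equation}
with $\rho>0$ and datum $(\rho_*,m_*)$. Define the mass coordinate by $x_X=\rho$, $x_t=-m$ and $x(0,\cdot)=X_*^{-1}$. As functions of $(t,x)$, the quantities $v=1/\rho$, $u=m/\rho$ and $P=\Pi-m^2/\rho$ solve the first two equations of \eqref{lin}. Moreover,
\begin{equation}\label{rK}
r=\Pi-\frac{m^2}\rho-\kappa(x)\rho^\gamma,\qquad\tilde K=\int_0^V\Big[\frac\Pi2+\frac{3-\gamma}{2(\gamma-1)}\kappa(x)\rho^\gamma\Big]dX .
\end{equation}
Apart from the variation of $\kappa$, the constraint $r\ge0$ and the functional $\tilde K$ are convex in these variables, as in \cite{V26}. This allows us to average.

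Fix $\alpha>0$ with
$$\int\Big[\frac{u_*^2}2+(1+\alpha)^2W(v_*,\kappa)\Big]dx<K_0-V\alpha .$$
We shall choose $\theta>0$ small, then $h>0$ small, and then an integer $N$ large. Constants $C$ do not depend on $\theta,h,N$ or $t$.

\emph{Step 2: the chain.} Consider particles of mass $\mu=(1-\theta)/N$ at positions $X_i(t)$, where $X_{i+N}=X_i+V$. Let them move by
$$\mu\ddot X_i=p_{i-1}-p_i,\qquad p_i=(1+\alpha)^2\kappa(i/N)\rho_i^\gamma,\qquad\rho_i=\frac\mu{X_{i+1}-X_i},$$
from $X_i(0)=X_*(i/N)$ and $\dot X_i(0)=N\int_{i/N}^{(i+1)/N}u_*$. Let $\hat\rho$, $\hat p$ and $\hat x$ be the step functions equal to $\rho_i$, $p_i$ and $\mu i$ on $(X_i,X_{i+1})$. The energy
$$\mathcal H=\sum_{i=1}^N\frac{\mu\dot X_i^2}2+\frac1{\gamma-1}\int_0^V\hat p\,dX$$
is conserved. It prevents collisions, so the motion is global and smooth. For large $N$ we have $\mathcal H<K_0-V\alpha$. The centre of mass is at rest, and so $|X_i(t)-X_i(0)|\le2V$.

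The measures
$$\rho^N=\sum\mu\,\delta_{X_i},\qquad m^N=\sum\mu\dot X_i\,\delta_{X_i},\qquad\Pi^N=k^N+\hat p,\qquad\text{where }k^N=\sum\mu\dot X_i^2\,\delta_{X_i},$$
solve \eqref{eul} exactly. Also $\hat x_X=\rho^N$ and $\hat x_t=-m^N$. The difference $\rho^N-\hat\rho$ has a primitive bounded by $\mu$, whence
\begin{equation}\label{close}
|\rho^N_h-\hat\rho_h|\le C/(Nh)\le\theta .
\end{equation}

\emph{Step 3: the missing mass.} Let $\rho'=\rho_*-\rho^N_h(0)$ and $m'=m_*-m^N_h(0)$. Then $m'$ has zero mean. As $N\to\infty$ and then $h\to0$, the pair $(\rho',m')$ tends to $\theta(\rho_*,m_*)$ in $C^1$. Fix $a\in C_c^\infty([0,\infty))$ with $a(0)=0$, $\dot a(0)=1$ and $|a|\,\|\p_Xm_*\|_\infty\le\frac12\min\rho_*$. The triple
$$(\rho^b,m^b,\Pi^b)=\Big(\rho'-a\,\p_Xm',\ \ \dot a\,m',\ \ -\ddot a\int_0^Xm'\Big)$$
solves \eqref{eul} and satisfies $\theta/C\le\rho^b\le C\theta$ and $|m^b|+|\Pi^b|\le C\theta$. We set
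$$\rho=\rho^N_h+\rho^b,\qquad m=m^N_h+m^b,\qquad\Pi=\Pi^N_h+\Pi^b+\alpha .$$
This is a smooth solution of \eqref{eul} with $\rho>0$ and the right datum.

\emph{Step 4: strictness.} The mass coordinate is
$$x(t,X)=\hat x_h(t,X)+X_*^{-1}(X)-\hat x_h(0,X)-a(t)m'(X)=\hat x_h(t,X)+\theta X_*^{-1}(X)+O(\theta).$$
Suppose that the cell $(X_i,X_{i+1})$ meets $(X-h,X+h)$. Since $\int_0^V\hat\rho^\gamma\le C$, H\"older's inequality gives
$$|\hat x_h(t,X)-\mu i|\le C\big(h^{1-1/\gamma}+1/N\big).$$
The bound on the displacements gives $|X_*^{-1}(X)-i/N|\le C$. Therefore $|x(t,X)-i/N|\le C\theta$, and for small $\theta$ we get $(1+\alpha)\kappa(i/N)\ge\kappa(x(t,X))$. By Jensen's inequality,
$$\hat p_h\ge(1+\alpha)\kappa(x)(\hat\rho_h)^\gamma .$$
By \eqref{close} we have $\rho\le\hat\rho_h+C\theta$, so that $\rho^\gamma\le(1+\alpha)(\hat\rho_h)^\gamma+C\theta$. Together with the Cauchy--Schwarz inequality, this gives
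$$\kappa(x)\rho^\gamma\le\hat p_h+C\theta,\qquad\frac{m^2}\rho\le k^N_h+\frac{(m^b)^2}{\rho^b}\le k^N_h+C\theta .$$
We insert these bounds into \eqref{rK} and use $\frac12+\frac{3-\gamma}{2(\gamma-1)}=\frac1{\gamma-1}$. For small $\theta$ and all $t\ge0$,
$$r\ge\alpha-C\theta\ge\frac\alpha2,\qquad\tilde K\le\mathcal H+\frac{V\alpha}2+C\theta\le K_0-\frac{V\alpha}4 .$$

\emph{Step 5: the initial pressure.} Return to the variables $(t,x)$ and let $g=P_*-P(0,\cdot)$. Choose $b\in C_c^\infty([0,1))$ with
$$b(0)=\dot b(0)=0,\quad\ddot b(0)=1,\quad|b|+|\dot b|\le\eta,\quad-\eta\le\ddot b\le1,\quad|\ddot b(t)|\le\eta\ \text{ for }t\ge\eta .$$
Add $(-bg'',-\dot bg',\ddot bg)$ to $(v,u,P)$. For $t\ge\eta$ the change is $O(\eta)$. For $t\le\eta$ the new triple lies within $O(\eta)$ of a convex combination of $(v_*,u_*,P_*)$ and $(v_*,u_*,P(0,\cdot))$. Since $r$ and $\tilde K$ are affine in $P$, the motion remains strict for small $\eta$.
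\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Take the subsolution of Proposition \ref{p:spread} and keep it on $[0,t_1]$. By Lemma \ref{l:smooth} and Proposition \ref{p:chain}, its value $(v,u,P,\kappa)$ at $t_1$ starts a strict relaxed motion on $[t_1,\infty)$. It remains to supply $E$ and $Q$.

At time $t_1$ we have $E=\En_{\lambda_1(x)}$, where $\lambda_1\in BV$ takes values in a compact subset of $(0,1)$. For $t\ge t_1$ put
$$\vartheta(t)=\min\Big\{1,\ \frac{K_0-\tilde K(t)}{\int\lambda_1(\En_1-\En_0)\,dx}\Big\}.$$
This function is positive and locally Lipschitz. We have $\vartheta(t_1)=1$ and $\int\En_{\vartheta\lambda_1}dx\le K_0$, with equality at $t_1$. The function
$$\pi\mapsto\int\En_{\vartheta\lambda_1}(v,u,P+\pi,\kappa)\,dx$$
has derivative at least $\frac12\int v\,dx$. So it equals $K_0$ at a unique $\pi(t)\ge0$, which is locally Lipschitz and vanishes at $t_1$. Replacing $P$ by $P+\pi(t)$ does not affect the momentum equation. After this replacement, define
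$$E=\En_{\vartheta\lambda_1}(v,u,P,\kappa),\qquad Q=-\p_t\int_0^xE .$$
Then $E\in\cB$ matches its previous value at $t_1$, and $\int E\,dx=K_0$. Hence $Q$ is periodic and locally bounded, and \eqref{lin} holds for all $t>0$. On bounded subintervals of $[t_1,\infty)$ the state lies in a compact subset of $\cS$. We have built a subsolution on $[0,\infty)$, and Theorem \ref{t:ci} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
(i) If some jump emits a shock, Theorem \ref{t:main} applies. Otherwise $u_0$ has no downward jump, so it is constant by periodicity. Then there are no rarefactions either, and $U_0$ is a stationary solution.

(ii) Restart at $t_*$ and apply Theorem \ref{t:main}.

(iii) Approximate the datum uniformly by one that is smooth except for a single weak jump and is constant on each side near that jump. Choose its two states on a forward simple wave curve, with the larger sound speed $c=\sqrt{-p_v}$ on the left. In such a simple wave $c_t+cc_x=0$, and $u$ is an increasing function of $c$. Replace the jump by a smooth monotone simple wave of width $O(t_*)$ with $c_x\ge-1/t_*$, where equality holds exactly on one nondegenerate interval. For small $t_*$ the solution is smooth on $[0,t_*)$. At time $t_*$ it is in $BV$ and has a single jump, across which $u$ decreases. Now (ii) applies.
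\end{proof}

\begin{remark}[What is not proved]\label{r:scope}
For a datum that emits no shock, in particular a smooth one, we obtain a global solution only if a local solution reaches a profile as in Corollary \ref{c:main}(ii). We have not shown that every breakdown of a smooth solution leads to such a profile. We do not treat cavitating jumps, large shock-free jumps with nonconstant surroundings, non-periodic data on the line, or $\gamma\ge3$. The solutions are not unique, and we do not claim that they are in $BV$ or that they are limits of viscous flows.
\end{remark}

\appendix
\section{Splitting of small defects}\label{app}

\begin{proof}[Proof of Lemma \ref{l:small}]
Write $W_k=\p_v^kW$, so that $W_1=-p$, and put
$$c=\sqrt{W_2},\qquad g=-\frac{W_3}{2W_2}=\frac{\gamma+1}{2v},\qquad d=r-ge .$$
Let $(v_0,u_0,\kappa_0)$ be the coordinates of $z_0$. Consider the open set
$$\cV=\big\{e>0,\ \ |j|<ce/2,\ \ |d|<e^{3/2},\ \ |v-v_0|+|u-u_0|+|\kappa-\kappa_0|+M\sqrt e<\delta\big\}.$$
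It contains points with $j=0$ and $\kappa=\kappa_0$ arbitrarily close to $z_0$. We show that, for suitable $M\ge1$ and small $\delta$, each $z\in\cV$ lies on a wave segment whose endpoints belong to $\cV$ and have energy defect at most $\frac45e(z)$. Since $|r|+|j|\le Ce$ on $\cV$, iteration then shows that $\cV$ is reducible.

Let $a=\sqrt e<\delta$. The constants in $O(\cdot)$ below do not depend on $M$ or $\delta$. Put $A=gW_3/4$ and $B=(W_4+gW_3)/6$. Then
$$A+B=\frac{(\gamma+1)(3-\gamma)W_2}{24v^2}\ne0 .$$
Define
$$\tau=\frac e{4W_2},\qquad b=-\frac d{(A+B)\tau},\qquad\nu=(A+B)b^2+B\tau-\frac34g_ve,\qquad\mu=\frac{W_3b}2+\nu .$$
Thus $b,\mu=O(a)$ and $\nu=O(a^2)$. In \eqref{line} take $\beta=W_2b-p$ and $\sigma^2=W_2+\mu$, with the sign of $\sigma$ chosen so that $\sigma j\ge0$. Let $s_-<0<s_+$ be the roots of
$$s^2=bs+\tau .$$
They are $O(a)$. For $s=s_\pm$, Taylor's formula gives
\begin{align*}
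e(s)&=e+W_2(bs-s^2)-\tfrac12\mu s^2-\tfrac16W_3s^3+O(a^4)=\tfrac34e+O(a^3),\\
r(s)&=r-\mu s+\tfrac12W_3s^2+\tfrac16W_4s^3+O(a^4),\\
j(s)&=j+\sigma(W_2b+r)s-\sigma^3s^2=j-\tfrac14\sigma e+O(a^3).
\end{align*}
We also have $g(v+s)e(s)=g\,e(s)+\frac34g_ves+O(a^4)$ and $gW_2=-W_3/2$. Consequently,
$$d(s)=d-\big(\nu+\tfrac34g_ve\big)s+Abs^2+Bs^3+O(a^4).$$
Substitute $s^2=bs+\tau$ and $s^3=(b^2+\tau)s+b\tau$. The constant term becomes $d+(A+B)b\tau=0$, and the coefficient of $s$ vanishes by the choice of $\nu$. Hence $d(s_\pm)=O(a^4)$.

For small $\delta$ it follows that, at $s=s_\pm$,
$$\tfrac12e\le e(s)\le\tfrac45e,\qquad|d(s)|<e(s)^{3/2},\qquad|j(s)|\le\tfrac14ce+O(a^3)<\tfrac12c(v+s)\,e(s).$$
Finally, $|v(s)-v|+|u(s)-u|\le C_1a$ with some $C_1\ge1$, while $\sqrt{e(s)}\le\frac9{10}a$. With $M=10C_1$ the last inequality in the definition of $\cV$ is preserved, and so $z(s_\pm)\in\cV$.
\end{proof}

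\end{document}
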